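\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\kk}{\mathbf k}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\grt}{\mathfrak{grt}_1}
\newcommand{\der}{\mathfrak{der}}
\newcommand{\out}{\mathfrak{out}}
\newcommand{\GRT}{\mathsf{GRT}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pr}{\mathrm{pr}}
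\newcommand{\res}{\mathrm{res}}
\newcommand{\hk}{\hat\otimes\kk}
\newcommand{\vP}[1]{\fP_{\overrightarrow{#1}}}

\title[$\GRT_1(\kk)$ as a stabilizer and as an outer automorphism group]{The Grothendieck-Teichm\"uller group $\GRT_1(\kk)$ as the stabilizer of one morphism and as an outer automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Enriquez and Furusho described $\GRT_1(\kk)$ as the joint stabilizer of two outer morphisms $\ft_3\to\ft_4$ of infinitesimal braid Lie algebras, subject to an inertia condition. We prove that one morphism suffices and that the inertia condition can be dropped. We determine exactly which of the operadic morphisms $\ft_m\to\ft_n$ $(m,n\geq3)$, and of their framed spherical analogues, have $\GRT_1(\kk)$ as stabilizer, and we classify the deformations of the cabling morphisms. The underlying fact is that $\GRT_1(\kk)$ is the whole unipotent outer automorphism group of the completion of $\ft_n$ for every $n\geq4$. We then show that, over a field of characteristic zero and for $N\geq5$, the outer automorphism group of the completed Lie algebra of infinitesimal braids with $N$ strands on the sphere is $\GRT\times S_N$. The same holds for its completed enveloping algebra, regarded only as an associative algebra.
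\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\subsection{Introduction}

The group scheme $\GRT_1$ goes back to Drinfeld \cite{Dr}, who showed that it acts simply transitively on associators. It is prounipotent, and its Lie algebra $\grt$ is cut out by explicit linear equations in a free Lie algebra of rank two. In degrees $\geq3$, the pentagon equation implies the other ones \cite{F1}. A proof that $\grt$ is free, with one generator in each odd degree $\geq3$, was recently given in \cite{OAI} (see also \cite{W}).

Several works realize $\GRT_1$ as a group of symmetries of infinitesimal braids. In \cite{BN,Fr}, it acts on all the Lie algebras $\ft_n$ of infinitesimal braids on the plane at once, and is required to respect the operations relating them. Ihara considered a single Lie algebra $\fP_N$ of infinitesimal braids on the sphere, with generators $X_{ij}$, and imposed two conditions on its derivations. A derivation is called \emph{special}, or inertia-preserving, if it sends each $X_{ij}$ into $[\fP_N,X_{ij}]$. Let $\mathcal D_N$ be the Lie algebra of $S_N$-invariant outer classes of special derivations of positive degree.

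\begin{theorem}[see \cite{I1,I2}]
For every $N\geq5$, one has $\mathcal D_N\simeq\grt$.
\end{theorem}

A description by stabilizers was found in \cite{EF}. For a graded Lie algebra $\fa$ and a commutative $\Q$-algebra $\kk$, write $\fa\hk$ for the degree completion of $\fa\otimes\kk$. Write $\Out_1(\fa\hk)$ for the group of its filtered automorphisms inducing the identity on the associated graded, modulo inner ones. The group $\Out_1(\fa\hk)\times\Out_1(\mathfrak b\hk)$ acts on the classes $\overline\mu$ of morphisms $\mu:\fa\hk\to\mathfrak b\hk$ modulo conjugation by $\exp(\mathfrak b\hk)$. Let $\mu_{123},\mu_{124}:\ft_3\to\ft_4$ be the inclusions of the strands $1,2,3$ and $1,2,4$.

\begin{theorem}[see \cite{EF}, Thms. 2--4]\label{thm:EF}
The group $\GRT_1(\kk)$ is the stabilizer of the pair $(\overline\mu_{123},\overline\mu_{124})$ in $\exp(\mathfrak G_{\mathrm{inert}}\hk)\times\Out_1(\ft_4\hk)$, where the first factor is the inertia-preserving subgroup of $\Out_1(\ft_3\hk)$. A similar statement holds for the Lie algebras $\vP4,\vP5$ of framed infinitesimal braids on the sphere.
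\end{theorem}

For profinite groups more is known. Harbater and Schneps \cite{HaS} proved an analogue of Ihara's theorem. Hoshi, Minamide and Mochizuki (\cite{HMM}, Cor. C; see also \cite{MN}) then removed its inertia and symmetry conditions: for $N\geq5$, the outer automorphism group of the profinite, or pro-$\ell$, fundamental group of $M_{0,N}$ is the product of $S_N$ and the corresponding Grothendieck-Teichm\"uller group. This does not directly give a prounipotent statement, since an automorphism of the $\Q_\ell$-prounipotent completion need not preserve the pro-$\ell$ subgroup.

We show here that the auxiliary conditions in the two theorems above are all superfluous. Let $\out_+(\fa)$ be the Lie algebra of all outer derivations of $\fa$ of positive degree. Ihara's theorem provides injective morphisms $\theta_n:\GRT_1(\kk)\to\Out_1(\ft_n\hk)$ for $n\geq3$.

\begin{theorem}[see Thm. \ref{thm:out}]\label{intro:out}
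For $n\geq4$, one has $\out_+(\ft_n)=\out_+(\fP_{n+1})=\mathcal D_{n+1}\simeq\grt$, and $\theta_n$ is an isomorphism.
\end{theorem}

A map $\phi:[0,n]\to[0,m]$ defines a morphism $\vec\mu_\phi:\vP{m+1}\to\vP{n+1}$. If $\phi(0)=0$, it also defines a morphism $\mu_\phi:\ft_m\to\ft_n$ (\S\ref{sec:braids}). The morphisms $\mu_{123},\mu_{124}$ are of this form. Thm. \ref{thm:EF} is strengthened as follows.

\begin{theorem}[see Thm. \ref{thm:stab}]\label{intro:stab}
Let $m,n\geq3$. The stabilizer of $\overline\mu_\phi$ in the whole group $\Out_1(\ft_m\hk)\times\Out_1(\ft_n\hk)$ is the image of $\GRT_1(\kk)$ under $(\theta_m,\theta_n)$ if and only if
\[
|\mathrm{im}\,\phi|\geq4\quad\text{and}\quad(m,n)\neq(3,3).
\]
The same holds for $\vec\mu_\phi$. In particular,
\[
\GRT_1(\kk)\simeq\mathrm{Stab}_{\Out_1(\ft_3\hk)\times\Out_1(\ft_4\hk)}(\overline\mu_{123}).
\]
\end{theorem}

We also determine the orbits. A morphism is said to be \emph{tangent} to $\mu_\phi$ if it agrees with $\mu_\phi$ modulo terms of degree $\geq2$.

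\begin{theorem}[see Thm. \ref{thm:orbit}]\label{intro:orbit}
Let $m\geq3$ and let $\phi$ be surjective. The outer morphisms $\ft_m\hk\to\ft_n\hk$ tangent to $\mu_\phi$ form a single orbit if and only if all fibers of $\phi$ have at most two elements. In that case, $\Out_1(\ft_m\hk)$ acts simply transitively on them.
\end{theorem}

Finally, one can dispense with unipotence, and even with the Lie structure. Set $\GRT(\kk):=\GRT_1(\kk)\rtimes\kk^\times$.

\begin{theorem}[see Thm. \ref{thm:full}]\label{intro:full}
Let $N\geq5$, and assume that $\kk$ has no idempotents other than $0,1$. Then
\[
\Out(\fP_N\hk)\simeq\GRT(\kk)\times S_N\simeq\Out(U(\fP_N)\hk),
\]
where the last group consists of the outer classes of all automorphisms of the filtered associative algebra, with no condition on the coproduct.
\end{theorem}

The bounds $n\geq4$ and $N\geq5$ are optimal (Rem. \ref{rem:three}). One consequence of Thm. \ref{intro:out} is that, for $n\geq4$, every formality isomorphism of the pure braid group on $n$ strands is conjugate to the one defined by a unique associator (Cor. \ref{cor:ass}). Combined with \cite{OAI}, which our proofs do not use, it also shows that $\out_+(\ft_n)$ is a free Lie algebra for $n\geq4$.

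The proofs rely on the theorems of Ihara and Furusho recalled in \S\ref{sec:grt}. The main new ingredient is a cohomological vanishing statement (Prop. \ref{prop:normal}), which forces derivations to preserve inertia. It extends Ihara's computation of the centralizer of $X_{ij}$ (\cite{I1}, Prop. 3.3.1). Lem. \ref{lem:inj} extends the injectivity theorem of \cite{I1} to arbitrary derivations of positive degree. Reading off the pentagon from conjugating elements follows \cite{I2,HaS}, and the use of an erasing morphism as a retraction onto a centralizer is borrowed from \cite{EF}, \S1.3. Recovering the erasing morphisms intrinsically is the strategy of \cite{HMM}; in our setting, this step (Lem. \ref{lem:quot}(a)) is essentially the known description of the resonance variety of the braid arrangement \cite{CS}. Thm. \ref{intro:orbit} may be compared with the classification of sections for discrete pure braid groups in \cite{Ch}.

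Background is collected in \S\ref{sec:1}, and the vanishing statement is proved in \S\ref{sec:2}. We prove Thm. \ref{intro:out} in \S\ref{sec:3}, Thms. \ref{intro:stab} and \ref{intro:orbit} in \S\ref{sec:4}, and Thm. \ref{intro:full} in \S\ref{sec:5}. The ground field is $\Q$ unless stated otherwise, $V[d]$ is the degree $d$ part of $V$, and $\kk$ is a nonzero commutative $\Q$-algebra. Morphisms between completions are $\kk$-linear and filtered.

\section{Infinitesimal braid Lie algebras and $\grt$}\label{sec:1}

We fix notation for the Lie algebras of infinitesimal braids (\S\ref{sec:braids}), then state the results on $\grt$ that will be used (\S\ref{sec:grt}).

\subsection{Lie algebras of infinitesimal braids on the plane and on the sphere}\label{sec:braids}

The Lie algebra $\ft_n$ has generators $t_{ab}=t_{ba}$ of degree $1$, for $a\neq b\in[1,n]$. Its relations are $[t_{ab},t_{cd}]=0$ and $[t_{ab},t_{ac}+t_{bc}]=0$, where different letters denote different indices. The following facts are standard (see \cite{Dr,I1}). The center of $\ft_n$ is spanned by $z_n:=\sum_{a<b}t_{ab}$. One has $\ft_n=F\rtimes\ft_{n-1}$, where $F$ is free on $t_{1n},\dots,t_{n-1,n}$. In particular, $\ft_3$ is the product of $\Q z_3$ and the free Lie algebra on any two of the $t_{ab}$.

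On the sphere we label the points by $[0,n]$, the point $0$ being at infinity. For $n\geq3$, set $\fP_{n+1}:=\ft_n/\Q z_n$. Let $X_{ab}$ be the class of $t_{ab}$, and let $X_{0a}=X_{a0}:=-\sum_{b\in[1,n]\smallsetminus\{a\}}X_{ab}$. The Lie algebra $\fP_{n+1}$ has trivial center, and $S_{n+1}$ acts on it by permuting the labels. Erasing the point $a$ defines a surjection $\pr_a:\fP_{n+1}\to\fP_n$, where $\fP_3=0$. Its kernel is generated by the $X_{ab}$, $b\neq a$, with the single relation $\sum_bX_{ab}=0$. If $a,b,c,d$ are the four labels of $\fP_4$, then $\fP_4$ is free on $X_{ab},X_{bc}$, and $X_{ab}=X_{cd}$.

The framed Lie algebra $\vP{n+1}$ has generators $\vec X_{ab}=\vec X_{ba}$, for $a,b\in[0,n]$. Its relations say that the $\vec X_{aa}$ are central, that $\sum_b\vec X_{ab}=0$, and that $[\vec X_{ab},\vec X_{cd}]=0$ for distinct $a,b,c,d$. Eliminating the $\vec X_{0b}$ gives
\[
\vP{n+1}=\ft_n\oplus\bigoplus_{a=1}^n\Q\vec X_{aa},\qquad t_{ab}=\vec X_{ab}.
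\]
Its quotient by its center is $\fP_{n+1}$.

A map $\phi:[0,n]\to[0,m]$ with fibers $B_i:=\phi^{-1}(i)$ defines
\[
\vec\mu_\phi:\vP{m+1}\to\vP{n+1},\qquad \vec X_{ij}\mapsto\sum_{a\in B_i,\,b\in B_j}\vec X_{ab},
\]
and $\vec\mu_{\phi\circ\psi}=\vec\mu_\psi\vec\mu_\phi$. We call $\phi$ \emph{pointed} if $\phi(0)=0$; pointed maps are the partially defined maps of \cite{EF}. For such $\phi$, the morphism $\vec\mu_\phi$ restricts to $\mu_\phi:\ft_m\to\ft_n$.

We call these morphisms \emph{erasing} if $\phi$ is injective, and \emph{cabling} if $\phi$ is surjective. A \emph{simple doubling} is a cabling morphism with $n=m+1$. Thus the inclusion $\ft_{n-1}\subset\ft_n$ is a simple doubling of the point $0$. Erasing morphisms are surjective. A cabling morphism has a left inverse, namely the erasing morphism which keeps one point $b_i$ in each $B_i$ (with $b_0=0$ in the pointed case).

Let $\der_+(\fa)$ be the Lie algebra spanned by the homogeneous derivations of $\fa$ of positive degree, and let $\out_+(\fa):=\der_+(\fa)/\ad(\fa)$.

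\begin{lemma}[see \cite{EF}, \S1.5]\label{lem:same}
For $n\geq3$, the Lie algebras $\ft_n$, $\vP{n+1}$ and $\fP_{n+1}$ have the same $\der_+$ and the same $\out_+$.
\end{lemma}

\begin{proof}
Each of them is the product of a copy of $\fP_{n+1}$ and of its center, which lies in degree $1$. A derivation preserves the center, so it kills the center if its degree is positive. Its values lie in degrees $\geq2$, where the three Lie algebras coincide.
\end{proof}

We use these identifications freely.

\subsection{The Lie algebra $\grt$}\label{sec:grt}

Let $\mathfrak G$ be the part of degree $\geq2$ of the free Lie algebra on $e_0,e_1$. For $C\in\mathfrak G$, define $D_C\in\der_+(\ft_3)$ by
\[
D_C(t_{12})=D_C(z_3)=0,\qquad D_C(t_{23})=[C(t_{23},t_{12}),t_{23}].
\]
The map $C\mapsto[D_C]\in\out_+(\ft_3)$ is injective. Indeed, the centralizer of $t_{ab}$ in $\ft_3$ lies in degree $1$, so $D_C=\ad_u$ forces first $u$ to be central and then $C=0$.

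The Lie algebra $\grt$ consists of the $C\in\mathfrak G$ such that $C(x,y)+C(y,x)=0$, such that $C(x,y)+C(y,z)+C(z,x)=0$ whenever $x+y+z=0$, and such that
\begin{equation}\label{eq:5}
\sum_{i\in\mathbb Z/5}C(X_{i,i+1},X_{i+1,i+2})=0\quad\text{in }\fP_5.
\end{equation}
It is supported in degrees $\geq3$. Its bracket is the one for which $C\mapsto D_C$ is a morphism.

\begin{theorem}[see \cite{F1}, Thm. 3]\label{thm:F}
A homogeneous $C\in\mathfrak G$ of degree $\geq3$ satisfying \eqref{eq:5} belongs to $\grt$.
\end{theorem}

\begin{theorem}[see \cite{I2}, and \cite{F2}, \S2]\label{thm:I}
There are injective graded Lie algebra morphisms $\rho_n:\grt\to\out_+(\fP_{n+1})$, $n\geq3$, with the following properties.

(a) One has $\rho_3(C)=[D_C]$.

(b) The class $\rho_n(C)$ is special and $S_{n+1}$-invariant. For $n\geq4$, the image of $\rho_n$ is $\mathcal D_{n+1}$.

(c) For $n\geq4$, each $\pr_a$ intertwines any representative of $\rho_n(C)$ with a representative of $\rho_{n-1}(C)$.
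\end{theorem}

For the Lie algebras $\fa$ above, the exponential identifies $\der_+(\fa)\hk$ with the group $\Aut_1(\fa\hk)$ of automorphisms tangent to the identity. It also identifies $\out_+(\fa)\hk$ with $\Out_1(\fa\hk)$ (\cite{EF}, \S3.2). One has $\GRT_1(\kk)=\exp(\grt\hk)$, and we let $\theta_n$ be the injective group morphism obtained by exponentiating $\rho_n$.

\section{Cohomology of the cabling morphisms}\label{sec:2}

The goal of this section is Prop. \ref{prop:normal}. After some generalities on graded modules (\S\ref{sec:aux}), we treat a family of elementary modules (\S\ref{sec:Aij}), to which the general case is then reduced (\S\ref{sec:normal}).

\subsection{Auxiliary results}\label{sec:aux}

Let $\fg$ be a graded Lie algebra generated by finitely many elements of degree $1$. Modules are graded and bounded below. Every $1$-cocycle is a finite sum of homogeneous ones.

\begin{lemma}\label{lem:tensor}
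Let $M,M'$ be $\fg$-modules.

(a) If $M^\fg=0$, then $(M\otimes M')^\fg=0$.

(b) If $H^1(\fg,M)=0$, then $H^1(\fg,M\otimes M')=0$.
\end{lemma}

\begin{proof}
Filter $M\otimes M'$ by the submodules $M\otimes M'[\geq r]$. The successive quotients are direct sums of shifted copies of $M$, which gives (a). For (b), let $c$ be a cocycle of degree $d$ with values in $M\otimes M'[\geq r]$. After subtracting a coboundary, its values lie in $M\otimes M'[\geq r+1]$. For large $r$, this submodule is zero in degree $d+1$. Then $c$ vanishes on the generators, so $c=0$.
\end{proof}

Until the end of \S\ref{sec:2}, we fix $m\geq3$ and write $z:=z_m$.

\begin{definition}
A $\ft_m$-module $M$ is \emph{regular} if $z$ acts injectively on $M$ and $(M/zM)^{\ft_m}=0$.
\end{definition}

Direct sums and direct summands of regular modules are regular.

\begin{lemma}\label{lem:reg}
(a) If $M$ is regular, then $M^{\ft_m}=0$ and $H^1(\ft_m,M)=0$.

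(b) Let $M=M^0\supset M^1\supset\cdots$ be a filtration by graded submodules, such that $M^r[d]=0$ for each $d$ and large $r$. If every $M^r/M^{r+1}$ is regular, then so is $M$.

(c) If $M$ is regular, then so is $M\otimes M'$ for any module $M'$.
\end{lemma}

\begin{proof}
(a) The first claim is clear. A cocycle $c$ satisfies $\xi\,c(z)=z\,c(\xi)$ for all $\xi\in\ft_m$. So the class of $c(z)$ in $M/zM$ is invariant, hence zero. After subtracting a coboundary we have $c(z)=0$. Then $z\,c(\xi)=0$ for all $\xi$, so $c=0$.

(b) Since $z$ is injective on each quotient, it is injective on $M$, and $zM\cap M^r=zM^r$. Let $u\in M^r$ be homogeneous with $\ft_mu\subset zM$. Then $\ft_mu\subset zM^r$, so $u\in zM^r+M^{r+1}$ by regularity of $M^r/M^{r+1}$. Iterating gives $u\in zM$.

(c) Apply (b) to the filtration used in Lem. \ref{lem:tensor}.
\end{proof}

\subsection{The modules $A_{ij}$}\label{sec:Aij}

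In $\ft_{m+1}$, put $y_l:=t_{l,m+1}$ for $l\in[1,m]$, and $y_0:=y_1+\dots+y_m$. Let $A\subset U(\ft_{m+1})$ be the free associative algebra on $y_1,\dots,y_m$. For distinct $i,l,l'\in[1,m]$, one has
\begin{equation}\label{eq:act}
[t_{il},y_i]=[y_i,y_l],\qquad[t_{il},y_{l'}]=0.
\end{equation}
For $i\in[0,m]$, let $s_i:\ft_m\to\ft_{m+1}$ be the simple doubling attached to the map which fixes $[0,m]$ and sends $m+1$ to $i$. Then $s_i(\ft_m)$ commutes with $y_i$. Moreover $s_i(z)=z_{m+1}-y_i$, and $s_i(\xi)-s_j(\xi)\in A$ for all $\xi$.

For $i,j\in[0,m]$, let $A_{ij}$ be the space $A$ with the $\ft_m$-action
\[
\xi\cdot a:=s_i(\xi)\,a-a\,s_j(\xi).
\]
In particular $z\cdot a=ay_j-y_ia$. The action on the subspace $\Q[y_i]\subset A_{ii}$ is trivial.

\begin{lemma}\label{lem:Aij}
The modules $A_{ii}/\Q[y_i]$, and $A_{ij}$ for $i\neq j$, are regular.
\end{lemma}

\begin{proof}
Put $u:=y_i$. Define a set $L$ and elements $\eta_l\in\ft_m$, $l\in L$, as follows:
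\begin{align*}
&L:=[1,m]\smallsetminus\{i\},&&\eta_l:=t_{il}&&\text{if }i\geq1,\\
&L:=[1,m-1],&&\eta_l:=-\textstyle\sum_{l'\in[1,m]\smallsetminus\{l\}}t_{ll'}&&\text{if }i=0.
\end{align*}
Then $A$ is free on $u$ and the $y_l$, $l\in L$. Call \emph{height} the degree in $u$ with respect to these generators. Let $R$ be the subalgebra generated by the $y_l$, $l\in L$, and let $R_+$ be its augmentation ideal. It is free of rank $m-1\geq2$.

By \eqref{eq:act}, the derivation $\ad\,s_i(\eta_l)$ of $A$ kills $u$, sends $y_{l'}$ to $[y_l,y_{l'}]$ for $l'\in L\smallsetminus\{l\}$, and sends $y_l$ to $\pm[y_l,u]$. It is therefore the sum of a derivation raising the height by one and of the derivation $\partial_l$ given by
\[
\partial_l(u)=0,\qquad\partial_l(a)=[y_l,a]\quad(a\in R).
\]

\emph{The case $i=j$.} Let $W\subset A$ be spanned by the nonempty words which neither begin nor end with $u$. Then $A/\Q[u]\simeq\Q[u]\otimes W\otimes\Q[u]$, and $z$ acts as the difference of the right and left multiplications by $u$. So $z$ is injective, and its cokernel is isomorphic to $W\otimes\Q[u]$, compatibly with the height and with the $\partial_l$.

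If this cokernel had a nonzero invariant, the component of lowest height of that invariant would be killed by all the $\partial_l$. Under the $\partial_l$, however, the cokernel is a direct sum of copies of the modules $R_+^{\otimes s}$, $s\geq1$, with the diagonal adjoint action. The center of $R$ is $\Q$, so $R_+$ has no invariants. By Lem. \ref{lem:tensor}(a), neither has $R_+^{\otimes s}$.

\emph{The case $i\neq j$.} The antipode gives $A_{ij}\simeq A_{ji}$, so we may assume $i\geq1$. The elements of height $\geq r$ form a submodule. By Lem. \ref{lem:reg}(b), it suffices to show that the successive quotients
\[
RuRu\cdots uR\simeq R^{\otimes r}\otimes R
\]
are regular. On such a quotient, $z$ acts by right multiplication of the last factor by the nonzero element $\bar y_j\in R[1]$ obtained from $y_j$ by setting $u=0$. It is injective, with cokernel $R^{\otimes r}\otimes(R/R\bar y_j)$.

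Since $s_i(\eta_l)-s_j(\eta_l)=y_l-\delta_{jl}u$, the element $\eta_l$ acts on the quotient by $a\mapsto\partial_l(a)+ay_l$. This is the sum of the adjoint actions of $y_l$ on the first $r$ factors and of left multiplication by $y_l$ on the last one. By Lem. \ref{lem:tensor}(a), it remains to see that no nonzero element of $R/R\bar y_j$ is killed by left multiplication by all of $R[1]$. Choose a basis of $R[1]$ containing $\bar y_j$, and another element $x$ of this basis. A word $xw$ ends with $\bar y_j$ only if $w$ does. Hence left multiplication by $x$ is injective on $R/R\bar y_j$.
\end{proof}

\subsection{The normal module of a cabling morphism}\label{sec:normal}

Let $\phi:[0,n]\to[0,m]$ be pointed and surjective. Choose points $b_i\in B_i$ with $b_0=0$, and let $p:\ft_n\to\ft_m$ be the corresponding left inverse of $\mu_\phi$. Let $Z_\phi\subset\ft_n$ be the Lie subalgebra generated by
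\[
t_{ab}\quad(a,b\geq1\text{ in the same fiber}),\qquad\sum_{b\notin B_0}t_{ab}\quad(a\in B_0\smallsetminus\{0\}).
\]
These elements commute with $\mu_\phi(\ft_m)$ and are killed by $p$. Therefore
\[
\fc_\phi:=\mu_\phi(\ft_m)\oplus Z_\phi
\]
is a Lie subalgebra of $\ft_n$, and the direct product of its two summands.

The generators of $Z_\phi$ attached to $B_i$ generate a copy of $\ft_{|B_i|}$; for $i=0$, all the points outside $B_0$ play the role of one strand. These copies commute, and erasing morphisms separate them. Hence
\begin{equation}\label{eq:Z}
Z_\phi\simeq\bigoplus_{i=0}^m\ft_{|B_i|}.
\end{equation}
We let $\ft_m$ act on $\ft_n$ through $\ad\circ\mu_\phi$.

\begin{proposition}\label{prop:normal}
For $m\geq3$, the $\ft_m$-module $\ft_n/\fc_\phi$ is regular. In particular, it has no invariants and $H^1(\ft_m,\ft_n/\fc_\phi)=0$.
\end{proposition}

\begin{proof}
We use induction on $n-m$. If $n=m$, the module is zero. Let $n>m$. After renumbering, $n$ is none of the $b_l$. Put $i:=\phi(n)$. Let $F\subset\ft_n$ be the free ideal on the $x_c:=t_{cn}$, $c\in[1,n-1]$, and let $T:=U(F)$.

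\emph{Step 1: the module $T$.} Let $\nu:\ft_{m+1}\to\ft_n$ be the cabling morphism attached to the map which sends $n$ to $m+1$ and agrees with $\phi$ elsewhere. For $l\in[1,m]$, one has $\nu(y_l)=\sum_{c\in B_l\smallsetminus\{n\}}x_c$. So $T$ is freely generated by these $m$ elements together with the $x_c$ for $c\in S:=[1,n-1]\smallsetminus\{b_1,\dots,b_m\}$. Identifying $A$ with $\nu(A)$, we get
\[
T=\bigoplus_{r\geq0}\ \bigoplus_{c_1,\dots,c_r\in S}Ax_{c_1}A\cdots x_{c_r}A.
\]
One has $\mu_\phi=\nu s_i$. Moreover $x_c$ commutes with $\nu s_{\phi(c)}(\ft_m)$, because $c$ and $n$ lie in the same fiber of the map defining $\nu s_{\phi(c)}$. Put $j_h:=\phi(c_h)$. In the commutator of $\mu_\phi(\xi)$ with $a_0x_{c_1}a_1\cdots x_{c_r}a_r$, insert the vanishing commutators $[x_{c_h},\nu s_{j_h}(\xi)]$. This shows that each summand of $T$ is a submodule, isomorphic up to a shift of degree to
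\[
A_{ij_1}\otimes A_{j_1j_2}\otimes\cdots\otimes A_{j_ri}.
\]

If some $j_h$ differs from $i$, one of the factors is regular by Lem. \ref{lem:Aij}. The summand is then regular by Lem. \ref{lem:reg}(c). Otherwise the summand is $A_{ii}^{\otimes(r+1)}$. Its quotient by the trivial submodule $\Q[y_i]^{\otimes(r+1)}$ has a finite filtration with successive quotients
\[
\Q[y_i]^{\otimes s}\otimes(A_{ii}/\Q[y_i])\otimes A_{ii}^{\otimes(r-s)},
\]
and is thus regular by the same lemmas and Lem. \ref{lem:reg}(b).

Let $T_0\subset T$ be the subalgebra generated by $\nu(y_i)$ and the $x_c$, $c\in S\cap B_i$. We have shown that $\ft_m$ kills $T_0$ and that $T/T_0$ is regular. In particular, $T_0$ is the kernel of $z$ on $T$.

\emph{Step 2: the module $F$.} The Poincar\'e-Birkhoff-Witt theorem gives a projection $T\to F$ which commutes with all derivations of $F$. By Step 1, it maps $T_0$ into $F_0:=F\cap T_0$. So $F/F_0$ is a direct summand of $T/T_0$, and is regular. The generators of $T_0$ are part of a basis of $F[1]$, so $F_0$ is the Lie algebra which they generate. They belong to $Z_\phi$, hence $F_0\subset Z_\phi$.

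\emph{Step 3: induction.} Let $\phi'$ be the restriction of $\phi$ to $[0,n-1]$. Let $\sigma:[0,n]\to[0,n-1]$ fix $[0,n-1]$ and send $n$ to $b_i$. Then $\mu_\phi=\mu_\sigma\mu_{\phi'}$, and $\ft_n=F\oplus\mu_\sigma(\ft_{n-1})$ as $\ft_m$-modules. By Step 2 and the induction hypothesis, the quotient of $\ft_n$ by $\fc':=F_0\oplus\mu_\sigma(\fc_{\phi'})$ is regular. One has $\mu_\sigma(Z_{\phi'})\subset Z_\phi$, as is seen on generators, so $\fc'\subset\fc_\phi$. Since $z$ kills $\fc_\phi$ and is injective on $\ft_n/\fc'$, we conclude that $\fc'=\fc_\phi$.
\end{proof}

\begin{corollary}\label{cor:special}
Let $m\geq3$, and let $\phi$ be as above.

(a) The centralizer of $\mu_\phi(z)$ in $\ft_n$ is $\fc_\phi$. The centralizer of $\mu_\phi(\ft_m)$ is $\Q\mu_\phi(z)\oplus Z_\phi$.

(b) Assume $n=m+1$. Every class in $\out_+(\ft_n)$ has a representative $D$ such that $D\mu_\phi=\mu_\phi E$ for some $E\in\der_+(\ft_m)$. For any such $D$, one has $E=pD\mu_\phi$ and $D(Z_\phi)=0$.

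(c) For $N\geq5$, every element of $\der_+(\fP_N)$ is special.
\end{corollary}

\begin{proof}
(a) holds because $z$ is injective on $\ft_n/\fc_\phi$.

(b) Here $Z_\phi$ is the line spanned by $z_n-\mu_\phi(z)$. Let $D$ be homogeneous of positive degree. The map $D\mu_\phi$ is a $1$-cocycle, and its image in $\ft_n/\fc_\phi$ is a coboundary. After adding to $D$ an inner derivation of the same degree, $D\mu_\phi$ takes its values in $\fc_\phi[\geq2]\subset\mu_\phi(\ft_m)$. This gives $E$, and applying $p$ gives the formula for $E$. Finally $D(z_n)=0$ and $E(z)=0$, so $D(Z_\phi)=0$.

(c) If the fiber of $\phi$ with two elements is $\{a,b\}$, then the image of $Z_\phi$ in $\fP_{n+1}$ is $\Q X_{ab}$. By (b), any derivation of positive degree agrees on $X_{ab}$ with an inner derivation.
\end{proof}

\section{Characterization of $\grt$ via derivations of infinitesimal braid Lie algebras}\label{sec:3}

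We show that an outer derivation is determined by its restriction to three strands (\S\ref{sec:res}) and that this restriction comes from $\grt$ (\S\ref{sec:four}). Thm. \ref{intro:out} follows in \S\ref{sec:concl}.

\subsection{Restriction of derivations}\label{sec:res}

Let $n\geq4$. Let $\iota:\ft_{n-1}\to\ft_n$ be the inclusion, and let $p$ erase the strand $n$. Define a linear map
\[
\res:\out_+(\ft_n)\to\out_+(\ft_{n-1}),\qquad[D]\mapsto[pD\iota].
\]
By Thm. \ref{thm:I}(c), one has $\res\circ\rho_n=\rho_{n-1}$.

\begin{lemma}\label{lem:inj}
For $n\geq4$, the map $\res$ is injective.
\end{lemma}

\begin{proof}
Consider a class of degree $d\geq1$ in the kernel. By Cor. \ref{cor:special}(b), it has a representative $D$ which preserves $\ft_{n-1}$ and is inner on it. We may therefore assume that $D$ vanishes on $\ft_{n-1}$. Put $x_i:=t_{in}$ for $i\in[1,n-1]$, and $y:=\sum_ix_i=z_n-z_{n-1}$. Then $D(y)=0$.

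Fix $i$, put $B:=[1,n-1]\smallsetminus\{i\}$, and let $\ft_B$ be generated by the $t_{ab}$ with $a,b\in B$. As $x_i$ commutes with $\ft_B$ and $D(\ft_B)=0$, the element $D(x_i)$ commutes with $\ft_B$. In degrees $\geq2$, the centralizer of $\ft_B$ lies in the copy of $\ft_3$ generated by
\[
t_{in},\qquad\sum_{b\in B}t_{bn},\qquad\sum_{b\in B}t_{ib}.
\]
For $n\geq5$, this is the second part of Cor. \ref{cor:special}(a), applied to the inclusion of $\ft_B$. For $n=4$, it is the first part, applied to the simple doubling with fiber $B$, because $\ft_B$ is then spanned by $z_4-\mu_\phi(z_3)$. It follows that $D(x_i)=f_i(x_i,y)$ for a Lie polynomial $f_i$ of degree $d+1$.

The equality $D(y)=0$ reads $\sum_if_i(x_i,y)=0$ in the free Lie algebra on the $x_i$. Choose distinct $i,j,l\in[1,n-1]$. Substitute $x_i=a$, $x_j=b$, $x_l=c-a-b$, with $a,b,c$ free variables, and set the other generators to $0$. We get
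\[
f_i(a,c)+f_j(b,c)+f_l(c-a-b,c)=0.
\]
Setting $b=0$ gives $f_l(c-a,c)=-f_i(a,c)$, and setting $a=0$ gives $f_l(c-b,c)=-f_j(b,c)$. So all the $f_i$ are equal to one polynomial $f$, and $f(a+b,c)=f(a,c)+f(b,c)$. Hence $f$ has degree one in its first argument. Thus there is $\lambda\in\Q$ such that $D(x_i)=\lambda\,\ad_y^d(x_i)$ for all $i$.

Apply $D$ to $[t_{12},x_1]=[x_1,x_2]$. Since $t_{12}$ commutes with $y$, we obtain
\[
\lambda\sum_{0<s<d}\binom ds[\ad_y^s(x_1),\ad_y^{d-s}(x_2)]=0.
\]
As $n\geq4$, the elements $x_1,x_2,y$ generate a free Lie algebra of rank $3$. By Lazard elimination, the brackets in this sum are linearly independent. So $\lambda=0$ or $d=1$. In both cases $D=\lambda\,\ad_y$, since $y$ commutes with $\ft_{n-1}$.
\end{proof}

\subsection{The case of four strands}\label{sec:four}

\begin{lemma}\label{lem:four}
The image of $\res:\out_+(\ft_4)\to\out_+(\ft_3)$ is contained in $\rho_3(\grt)$.
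\end{lemma}

\begin{proof}
Every derivation of degree $1$ of a free Lie algebra of rank $2$ is inner. It is therefore enough to consider a derivation $D$ of $\fP_5$ of degree $d\geq2$.

For $i\in\mathbb Z/5$, put $w_i:=X_{i,i+1}$, and let $L_i$ be the Lie subalgebra generated by $w_{i+2},w_{i+3}$. It commutes with $w_i$. The morphism $\pr_i$ maps $w_{i+2},w_{i+3}$ to free generators of $\fP_4$. So $L_i$ is free, and there is a graded Lie algebra retraction $r_i:\fP_5\to L_i$. In degrees $\geq2$, the centralizer of $w_i$ equals $L_i$. For $i=4$, this is Cor. \ref{cor:special}(a) for the inclusion $\ft_3\subset\ft_4$, since $w_4$ is the class of $z_3$. The other cases follow by cyclic symmetry.

By Cor. \ref{cor:special}(c), one has $D(w_i)=[a_i,w_i]$ with $a_i$ of degree $d$. The derivation $D-\ad_{a_i}$ kills $w_i$, so it preserves the centralizer of $w_i$. Its value $[a_{i+2}-a_i,w_{i+2}]$ on $w_{i+2}$ thus lies in $L_i$, and equals its image $[r_i(a_{i+2}-a_i),w_{i+2}]$ under $r_i$. Put $v_i:=a_i+r_i(a_{i+2}-a_i)$. Then
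\[
D(w_i)=[v_i,w_i],\qquad D(w_{i+2})=[v_i,w_{i+2}].
\]
Consequently $v_{i-2}-v_i$ commutes with $w_i$. Write $v_{i-2}-v_i=C_i(w_{i+3},w_{i+2})$ with $C_i\in\mathfrak G[d]$. Summing over $i$ gives
\begin{equation}\label{eq:five}
\sum_{i\in\mathbb Z/5}C_i(w_{i+3},w_{i+2})=0.
\end{equation}

The morphism $\pr_j$ kills $w_{j-1}$ and $w_j$. It sends $w_{j+1},w_{j+2},w_{j+3}$ to $x,y,x$, where $x,y$ freely generate $\fP_4$. Applying it to \eqref{eq:five} gives $C_j(x,y)=-C_{j-1}(y,x)$ for every $j$. Hence $C_j=C_{j-2}$. Since $5$ is odd, all the $C_j$ are equal to a single antisymmetric polynomial $C$. Then \eqref{eq:five} says that $C$ satisfies \eqref{eq:5}.

The derivation $D':=D-\ad_{v_4}$ kills $w_4$ and $w_1=X_{12}$. It sends $w_2=X_{23}$ to
\[
[v_2-v_4,X_{23}]=[C(X_{23},X_{12}),X_{23}].
\]
Viewed as a derivation of $\ft_4$, it therefore restricts to $D_C$ on $\ft_3$. If $d\geq3$, then $C\in\grt$ by Thm. \ref{thm:F}, and we are done.

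If $d=2$, then $C=\lambda[e_0,e_1]$ for some $\lambda\in\Q$. As $X_{13}=w_4-X_{12}-X_{23}$, one has $D'(X_{13})=-D'(X_{23})$. By Cor. \ref{cor:special}(c), this element lies in $[\fP_5[2],X_{13}]$. Applying $\pr_0$ gives $\lambda[[y,x],y]\in\Q\,[[y,x],x+y]$ in the free Lie algebra on $x,y$. Hence $\lambda=0$.
\end{proof}

\subsection{Characterization of $\grt$ in terms of the Lie algebra $\ft_n$}\label{sec:concl}

\begin{theorem}\label{thm:out}
For $n\geq4$, the morphism $\rho_n$ is an isomorphism. Hence $\theta_n$ identifies $\GRT_1(\kk)$ with each of the groups $\Out_1(\ft_n\hk)$, $\Out_1(\fP_{n+1}\hk)$ and $\Out_1(\vP{n+1}\hk)$.
\end{theorem}

\begin{proof}
Let $\delta\in\out_+(\ft_n)$. By Lem. \ref{lem:four}, its iterated restriction to $\ft_3$ is $\rho_3(C)$ for some $C\in\grt$. This is also the iterated restriction of $\rho_n(C)$. So $\delta=\rho_n(C)$ by Lem. \ref{lem:inj}. The statement on groups follows by exponentiation and Lem. \ref{lem:same}.
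\end{proof}

The next statement is the Lie algebra characterization of \cite{EF} (Thm. 2), with the inertia hypothesis and the condition involving $\mu_{124}$ both removed.

\begin{corollary}
An element $E\in\der_+(\ft_3)$ extends to a derivation of $\ft_4$ if and only if $[E]\in\rho_3(\grt)$. In particular,
\[
\grt=\{C\in\mathfrak G\mid D\mu_{123}=\mu_{123}D_C\text{ for some }D\in\der(\ft_4)\}.
\]
\end{corollary}

\begin{proof}
If $D$ extends $E$, then so does the part of $D$ of positive degree, and Lem. \ref{lem:four} applies. Conversely, by Cor. \ref{cor:special}(b), some representative of $\rho_4(C)$ extends a representative of $\rho_3(C)$. Inner derivations extend, so every representative of $\rho_3(C)$ extends. The last claim uses the injectivity of $C\mapsto[D_C]$ on $\mathfrak G$.
\end{proof}

\begin{remark}\label{rem:three}
Thm. \ref{thm:out} fails for $n=3$. Indeed, $\fP_4$ is free of rank $2$, so $\out_+(\fP_4)[2]$ has dimension $4-1=3$, whereas $\grt[2]=0$.
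\end{remark}

\section{Stabilizers and orbits of outer morphisms}\label{sec:4}

We now prove Thm. \ref{intro:stab} (\S\ref{sec:stab}) and a more precise form of Thm. \ref{intro:orbit} (\S\ref{sec:orbit}). We write $f\sim f'$ when two morphisms have the same outer class. In such relations, an outer automorphism stands for any of its representatives.

\subsection{A stabilizer interpretation of $\GRT_1(\kk)$}\label{sec:stab}

In this subsection, $m,n\geq3$ and $\phi:[0,n]\to[0,m]$ is a map. The letter $\mu$ denotes either $\vec\mu_\phi$ or, if $\phi$ is pointed, $\mu_\phi$.

\begin{lemma}\label{lem:equiv}
If $|\mathrm{im}\,\phi|\geq4$, then $\theta_n(g)\mu\sim\mu\,\theta_m(g)$ for all $g\in\GRT_1(\kk)$.
\end{lemma}

\begin{proof}
The map $\phi$ is a composite of bijections, of pointed injections $[0,l]\to[0,l+1]$ and of pointed surjections $[0,l+1]\to[0,l]$, always with $l\geq3$. The bijections can be taken pointed if $\phi$ is. So we may assume that $\phi$ is of one of these three types. It suffices to find, for each homogeneous $C\in\grt$, representatives $D$ of $\rho_n(C)$ and $E$ of $\rho_m(C)$ with $D\mu=\mu E$. One then extends $\kk$-linearly from a homogeneous basis of $\grt$ and exponentiates.

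For bijections and injections, Thm. \ref{thm:I}(b),(c) gives this equality modulo the center. Both sides take values in degrees $\geq2$, so it holds exactly.

For surjections, Cor. \ref{cor:special}(b) gives $D\mu_\phi=\mu_\phi E$ with $E=pD\mu_\phi$. By Thm. \ref{thm:I}(c), $E$ represents $\rho_m(C)$. In the framed case, we must also check the equality on $\vec X_{ii}$ for $i\in[1,m]$. The element $\vec\mu_\phi(\vec X_{ii})$ is the sum of a central element and an element of $Z_\phi$. So it is killed by $D$, and both sides vanish.
\end{proof}

\begin{theorem}\label{thm:stab}
The stabilizer of $\overline\mu$ in the product of the groups $\Out_1$ of the source and target of $\mu$ equals
\[
\Delta:=\{(\theta_m(g),\theta_n(g))\mid g\in\GRT_1(\kk)\}
\]
if and only if $|\mathrm{im}\,\phi|\geq4$ and $(m,n)\neq(3,3)$.
\end{theorem}

\begin{proof}
Assume both conditions, and put $l:=|\mathrm{im}\,\phi|-1\geq3$. Factoring $\phi$ through $[0,l]$ gives $\mu=\mu'q$, with $q$ an erasing morphism and $\mu'$ a cabling morphism. By Lem. \ref{lem:equiv}, $\Delta$ lies in the stabilizer. Conversely, let $\beta\mu\sim\mu\alpha$.

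Suppose $n\geq4$. By Thm. \ref{thm:out}, we may multiply $(\alpha,\beta)$ by an element of $\Delta$ so that $\beta=1$. Applying a left inverse of $\mu'$, we get $q\alpha\sim q$. If $m=3$, then $q$ is bijective and $\alpha=1$. If $m\geq4$, then $\alpha=\theta_m(h)$ for some $h$, and Lem. \ref{lem:equiv} gives $\theta_l(h)q\sim q$. Since $q$ is surjective and $\theta_l$ is injective, $h=1$.

Suppose $n=3$. Then $m\geq4$, so we may similarly assume $\alpha=1$. Here $l=3$, so $\mu$ is surjective, and $\beta\mu\sim\mu$ forces $\beta=1$.

It remains to treat the excluded cases. If $|\mathrm{im}\,\phi|\leq3$, then $\mu$ has abelian image and kills all elements of degree $\geq2$. Every pair $(\alpha,1)$ is then in the stabilizer, which thus differs from $\Delta$. If $|\mathrm{im}\,\phi|\geq4$ and $m=n=3$, then $\mu$ is bijective. The stabilizer then projects onto $\Out_1(\ft_3\hk)$, and $\Delta$ does not, by Rem. \ref{rem:three}.
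\end{proof}

In particular, $\overline\mu_{123}$ and $\overline\mu_{124}$ have the same stabilizer, and this stabilizer automatically preserves inertia. This recovers Thm. \ref{thm:EF}.

\subsection{Deformations of the cabling morphisms}\label{sec:orbit}

Let $m\geq3$, and let $\phi:[0,n]\to[0,m]$ be pointed and surjective. Let $\mathcal T_\phi$ be the set of outer classes of morphisms $\ft_m\hk\to\ft_n\hk$ tangent to $\mu_\phi$. Let $\mathcal N_\phi$ be the set of outer classes of morphisms $\chi:\ft_m\hk\to Z_\phi\hk$ with values in degrees $\geq2$.

\begin{theorem}\label{thm:orbit}
(a) The assignment $(\alpha,\chi)\mapsto\mu_\phi\alpha+\chi$ induces a bijection
\[
\Out_1(\ft_m\hk)\times\mathcal N_\phi\longrightarrow\mathcal T_\phi.
\]

(b) The orbit of $\overline\mu_\phi$ under $\Out_1(\ft_m\hk)\times\Out_1(\ft_n\hk)$ is the image of $\Out_1(\ft_m\hk)\times\{0\}$. It equals $\mathcal T_\phi$ if and only if $|B_i|\leq2$ for all $i\in[0,m]$.
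\end{theorem}

\begin{proof}
Write $\mu:=\mu_\phi$, $\fc:=\fc_\phi$ and $M:=(\ft_n/\fc)\otimes\kk$. By Prop. \ref{prop:normal}, $M^{\ft_m}=0$ and $H^1(\ft_m,M)=0$.

(a) Since $\fc$ is a direct product, the morphisms tangent to $\mu$ with image in $\fc\hk$ are exactly the $\mu\alpha+\chi$ with $\alpha\in\Aut_1(\ft_m\hk)$ and $\chi$ as above. Two of them are conjugate under $\exp(\fc\hk)$ if and only if their components $\alpha$ and $\chi$ are respectively conjugate. So we must prove two things: every $f$ tangent to $\mu$ has a conjugate with image in $\fc\hk$, and any element conjugating one such morphism to another lies in $\exp(\fc\hk)$.

Suppose that, for all $\xi\in\ft_m[1]$, the components of $f(\xi)$ of degree $\leq d$ lie in $\fc\otimes\kk$. This holds for $d=1$. Let $c(\xi)\in M[d+1]$ be the class of the component of degree $d+1$. Let $\sum_s[\xi_s,\xi'_s]=0$ be a quadratic relation of $\ft_m$. Modulo $\fc\otimes\kk$, the component of degree $d+2$ of $\sum_s[f(\xi_s),f(\xi'_s)]=0$ reads
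\[
\sum_s\big(\xi_s\cdot c(\xi'_s)-\xi'_s\cdot c(\xi_s)\big)=0.
\]
So $c$ extends to a $1$-cocycle, and $c(\xi)$ is the class of $[\mu(\xi),u]$ for some $u\in\ft_n[d]\otimes\kk$. The morphism $e^{\ad_u}f$ then satisfies the assumption with $d+1$ in place of $d$. The degrees of the successive elements $u$ tend to infinity, so the product of their exponentials converges. This proves the first claim.

Now suppose that $f$ and $e^{\ad_u}f$ are tangent to $\mu$ and have image in $\fc\hk$, but that $u\notin\fc\hk$. Let $u_d$ be the lowest component of $u$ which is not in $\fc\otimes\kk$. For $\xi\in\ft_m[1]$, the component of degree $d+1$ of $e^{\ad_u}f(\xi)$ is congruent to $[u_d,\mu(\xi)]$ modulo $\fc\otimes\kk$. So the class of $u_d$ is a nonzero invariant of $M$, a contradiction.

(b) Every morphism $\beta\mu$ with $\beta\in\Out_1(\ft_n\hk)$ is conjugate to some $\mu\alpha$. For $n\geq4$, this follows from Thm. \ref{thm:out} and Lem. \ref{lem:equiv}. For $n=3$, it holds because $\mu$ is bijective. This describes the orbit. If all $|B_i|\leq2$, then $Z_\phi$ lies in degree $1$ by \eqref{eq:Z}, and $\mathcal N_\phi=\{0\}$. Otherwise $Z_\phi$ contains an element $\zeta\neq0$ of degree $2$. Sending every $t_{ij}$ to $\zeta$ then defines a nonzero element of $\mathcal N_\phi$.
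\end{proof}

\section{Characterization of $\GRT(\kk)$ via full outer automorphism groups}\label{sec:5}

Two further computations are needed for Thm. \ref{intro:full}: that of the graded automorphisms of $\fP_N$ (\S\ref{sec:gr}), and that of the derivations of its enveloping algebra (\S\ref{sec:env}). The theorem is proved in \S\ref{sec:full}, and \S\ref{sec:ass} contains an application to associators.

\subsection{Graded automorphisms}\label{sec:gr}

In this subsection, we extend scalars to $\overline\Q$. For a set $I$ of four labels, let $\pr_I:\fP_N\to\fP_4$ erase all the labels outside $I$. One has $\pr_I(X_{ab})\neq0$ if and only if $a,b\in I$.

\begin{lemma}\label{lem:quot}
Let $N\geq4$.

(a) Every graded surjective morphism $f:\fP_N\to\fP_4$ has the same kernel as exactly one $\pr_I$.

(b) For $0\neq v\in\fP_N[1]$, let $\kappa(v)$ be the number of $I$ such that $\pr_I(v)\neq0$. Then $\kappa(v)\geq\binom{N-2}2$. For $N\geq5$, equality holds if and only if $v$ is proportional to some $X_{ab}$.
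\end{lemma}

\begin{proof}
(a) Put $v_{ab}:=f(X_{ab})$. Two elements of $\fP_4[1]$ commute only if they are linearly dependent. Some two of the $v_{ab}$ are independent, and their index pairs must meet; say they are $v_{12},v_{13}$. The sum $v_{12}+v_{13}+v_{23}$ commutes with both, so it is zero. For the same reason, $v_{ab}=0$ if $a,b\notin\{1,2,3\}$.

For $a\notin\{1,2,3\}$, the vectors $v_{1a},v_{2a},v_{3a}$ are multiples of $v_{23},v_{13},v_{12}$ respectively, and their sum is zero. So the three coefficients have a common value $\lambda_a$. The relation $\sum_bv_{1b}=0$ gives $\sum_a\lambda_a=1$. For $a\neq b$, the relation $[v_{1a},v_{2b}]=0$ gives $\lambda_a\lambda_b=0$. Hence exactly one $\lambda_a$ is nonzero, and $f$ factors through $\pr_{\{1,2,3,a\}}$. The induced graded surjection $\fP_4\to\fP_4$ is bijective. Uniqueness is clear.

(b) The case $N=4$ is trivial, and we proceed by induction. One has $\kappa(X_{ab})=\binom{N-2}2$. For $a\neq b$, the morphism $\pr_b$ maps the space $(\ker\pr_a)[1]$, of dimension $N-2$, onto a space of dimension $N-3$. So the common kernel of $\pr_a$ and $\pr_b$ in degree $1$ is spanned by $X_{ab}$. If $v$ is proportional to no $X_{ab}$, then at least $N-1$ of the $\pr_a(v)$ are therefore nonzero. With $\kappa(0):=0$, we get
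\[
(N-4)\,\kappa(v)=\sum_a\kappa(\pr_a(v))\geq(N-1)\binom{N-3}2.
\]
Hence $\kappa(v)\geq(N-1)(N-3)/2>\binom{N-2}2$.
\end{proof}

\begin{lemma}\label{lem:gr}
For $N\geq5$, the $\Q$-group scheme of graded automorphisms of $\fP_N$ is $\mathbb G_m\times S_N$. In particular, the derivations of degree $0$ are the multiples of the grading derivation.
\end{lemma}

\begin{proof}
This group scheme is closed in $\mathrm{GL}(\fP_N[1])$, and is smooth by Cartier's theorem. So it suffices to show that the natural morphism from $\mathbb G_m\times S_N$ is bijective on $\overline\Q$-points. The lines spanned by the $X_{ab}$ are pairwise distinct for $N\geq5$, which gives injectivity.

Let $g$ be a graded automorphism. By Lem. \ref{lem:quot}(a), it permutes the kernels of the $\pr_I$, so it preserves $\kappa$. By Lem. \ref{lem:quot}(b), it permutes the lines spanned by the $X_{ab}$. Two distinct such lines commute exactly when their index pairs are disjoint. Hence the induced permutation of pairs preserves the relation of meeting.

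The maximal families of mutually meeting pairs are the triangles, which have $3$ members, and the stars $\{\{a,b\}\mid b\neq a\}$, which have $N-1\geq4$ members. So $g$ permutes the stars. After composing with an element of $S_N$, we may assume $g(X_{ab})=c_{ab}X_{ab}$ with scalars $c_{ab}=c_{ba}$. For fixed $a$, the only linear relation among the $X_{ab}$ is $\sum_bX_{ab}=0$. So $c_{ab}$ is independent of $b$. By symmetry it is also independent of $a$.
\end{proof}

\subsection{Derivations of the enveloping algebra}\label{sec:env}

\begin{proposition}\label{prop:env}
Let $N\geq5$ and $\fg:=\fP_N$. Then $H^1(\fg,\fg^{\otimes r})=0$ for all $r\geq2$.
\end{proposition}

\begin{proof}
By Lem. \ref{lem:tensor}(b), it suffices to treat $r=2$. Let $F:=\ker\pr_0$ and $\mathfrak q:=\fg/F\simeq\fP_{N-1}$. We show that $H^1(\fg,F\otimes\fg)$ and $H^1(\fg,\mathfrak q\otimes\fg)$ both vanish. The long exact sequence then gives the result.

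\emph{Vanishing of $H^1(\fg,F\otimes\fg)$.} By Lem. \ref{lem:tensor}(b), it is enough to prove $H^1(\fg,F)=0$. Let $D$ be a derivation of $\fg$ of degree $d$ with values in $F$. If $d<0$, then $D$ kills the generators. If $d=0$, then $D=0$ by Lem. \ref{lem:gr}. If $d>0$, then $[D]=\rho_{N-1}(C)$ for some $C$, by Thm. \ref{thm:out}. As $D$ induces $0$ on $\mathfrak q$, Thm. \ref{thm:I}(c) gives $C=0$. So $D=\ad_u$, where the image of $u$ in $\mathfrak q$ is central, hence zero. Thus $u\in F$, and $D$ is a coboundary.

\emph{Vanishing of $H^1(\fg,\mathfrak q\otimes\fg)$.} We first show that the centralizer of $\ker\pr_0$ in $\fP_N$ is zero, by induction on $N\geq4$. For $N=4$, this centralizer is the center of $\fP_4$. Let $N\geq5$, and let $u$ commute with all the $X_{0b}$. For $a\neq0$, one has $\pr_a(u)=0$ by induction. So $u$ lies in the free Lie algebra $\ker\pr_a$ and commutes with its free generator $X_{0a}$. Hence $u\in\Q X_{0a}$. Using two values of $a$ gives $u=0$.

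Since $F$ acts trivially on $\mathfrak q$, it follows that $(\mathfrak q\otimes\fg)^F=0$. The inflation-restriction sequence therefore embeds $H^1(\fg,\mathfrak q\otimes\fg)$ into
\[
H^1(F,\mathfrak q\otimes\fg)^{\mathfrak q}=\big(\mathfrak q\otimes H^1(F,\fg)\big)^{\mathfrak q}.
\]
The module $H^1(F,\fg)$ is graded and bounded below, because $F$ is finitely generated. The center of $\mathfrak q$ is zero. So this space vanishes by Lem. \ref{lem:tensor}(a).
\end{proof}

\subsection{The outer automorphism groups of $\fP_N$ and $U(\fP_N)$}\label{sec:full}

Let $\Out(\fP_N\hk)$ be the group of automorphisms of the filtered Lie algebra $\fP_N\hk$, modulo conjugations by $\exp(\fP_N\hk)$. Let $\Out(U(\fP_N)\hk)$ be the group of automorphisms of the filtered associative algebra $U(\fP_N)\hk$, modulo conjugations by units. In $\GRT(\kk)=\GRT_1(\kk)\rtimes\kk^\times$, the scalars act through the grading.

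\begin{theorem}\label{thm:full}
Let $N\geq5$.

(a) The natural morphism $\Out(\fP_N\hk)\to\Out(U(\fP_N)\hk)$ is an isomorphism.

(b) If $\kk$ has no idempotents other than $0,1$, then $\Out(\fP_N\hk)\simeq\GRT(\kk)\times S_N$.
\end{theorem}

\begin{proof}
Write $\fg:=\fP_N$ and $U:=U(\fg)$. Inner automorphisms act trivially on the associated graded. So each of the two groups is the semidirect product of its subgroup $\Out_1$, formed by the classes tangent to the identity, and of the group of graded automorphisms.

(a) The graded automorphisms of $\fg\otimes\kk$ and of $U\otimes\kk$ are the same. In both cases they are the linear automorphisms of $\fg[1]\otimes\kk$ which preserve the quadratic relations.

A unit of $U\hk$ is the product of a scalar and the exponential of an element without constant term. Hence the subgroup $\Out_1$ for $U$ is obtained by exponentiating the outer derivations of $U$ of positive degree. These form the part of positive degree of $H^1(\fg,U)$, where $\fg$ acts by the adjoint action. By the Poincar\'e-Birkhoff-Witt theorem,
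\[
U\simeq\Q\oplus\fg\oplus\bigoplus_{r\geq2}S^r\fg
\]
as $\fg$-modules. The space $H^1(\fg,\Q)$ lies in degree $-1$. For $r\geq2$, the module $S^r\fg$ is a direct summand of $\fg^{\otimes r}$, so $H^1(\fg,S^r\fg)=0$ by Prop. \ref{prop:env}. Thus $\fg$ and $U$ have the same outer derivations of positive degree, and the same subgroups $\Out_1$.

(b) By Thm. \ref{thm:out} and Lem. \ref{lem:gr}, the group is $\GRT_1(\kk)\rtimes(\kk^\times\times S_N)$. The scalars act through the grading, and $S_N$ acts trivially by Thm. \ref{thm:I}(b).
\end{proof}

\subsection{Formality isomorphisms and associators}\label{sec:ass}

Let $\kk$ be a field of characteristic zero. Let $P_n(\kk)$ be the prounipotent completion of the pure braid group on $n$ strands, with standard generators $x_{ij}$. A \emph{formality isomorphism} is an isomorphism of prounipotent groups $P_n(\kk)\to\exp(\ft_n\hk)$ such that the logarithm of the image of $x_{ij}$ is $t_{ij}$ modulo degrees $\geq2$.

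We use the following facts from \cite{Dr}, \S5, and \cite{BN}. The associators over $\kk$ with parameter $1$ form a nonempty torsor under $\GRT_1(\kk)$. For the bracketing $((\bullet\bullet)\cdots)\bullet$, each associator $\Phi$ defines a formality isomorphism $\iota_\Phi$. One has $\iota_{g\Phi}=a(g)\iota_\Phi$, where $a(g)\in\Aut_1(\ft_n\hk)$ preserves $\ft_3\hk$ and induces on it an automorphism of class $\theta_3(g)$.

\begin{corollary}\label{cor:ass}
For $n\geq4$, every formality isomorphism of $P_n(\kk)$ is conjugate to $\iota_\Phi$ for exactly one associator $\Phi$ with parameter $1$.
\end{corollary}

\begin{proof}
The conjugacy classes of formality isomorphisms form a torsor under $\Out_1(\ft_n\hk)$. By Thm. \ref{thm:out}, the class of $a(g)$ is $\theta_n(h)$ for some $h$. Apply Lem. \ref{lem:equiv} to the inclusion $\ft_3\subset\ft_n$, and compose with its left inverse. This gives $\theta_3(h)=\theta_3(g)$, so $h=g$. Therefore $\Phi\mapsto\overline\iota_\Phi$ is a map of torsors over the isomorphism $\theta_n$, and is bijective.
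\end{proof}

\end{document}
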